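\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dat}{\mathbf d}
\newcommand{\Tm}{T_{\mathsf{Max}}}
\newcommand{\tB}{\widetilde\Box}
\newcommand{\m}{\mathfrak m}
\newcommand{\Rad}{\mathcal F}
\newcommand{\zone}{\mathcal W}
\newcommand{\step}[1]{\par\medskip\noindent\underline{\textbf{#1}}.}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[The boundary between global existence and shock formation]{The exact boundary between global existence and shock formation for small irrotational $3D$ compressible Euler flows}
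\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for small smooth data to launch a global classical solution of the $3D$ irrotational, isentropic compressible Euler equations. No symmetry is assumed, and the equation of state only has to be genuinely nonlinear at the background density. The data consist of a constant state, a density tail of size $\alpha/r$ with either sign, and an arbitrary perturbation $V$ that decays like $1/r^2$. For spherically symmetric $V$ much smaller than $|\alpha|$, Abbrescia, Speck and Yu proved that one sign of $\alpha$ leads to global existence and the other to shocks.

We prove that a full neighborhood of the constant state is divided in two by the graph of a Lipschitz function $\m_+$. The solution is future-global if and only if $\alpha\ge\m_+(V)$. Otherwise a shock forms, after a time that is at least exponential in $1/(\m_+(V)-\alpha)$. We show that $\m_+(V)>0$ unless $V=0$, and we compute $\m_+$ to leading order in terms of a Radon transform. The main new ingredient is a comparison principle: the nonlinear radiation field depends monotonically on the data.
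\end{abstract}

\maketitle

\section{Introduction}

We classify the long-time behavior of small classical solutions to the irrotational, isentropic compressible Euler equations on $\R^{1+3}$:
\begin{equation}\label{E:EULER}
\p_t\varrho+\dv(\varrho v)=0,\qquad \p_tv+v\cdot\nabla v+\varrho^{-1}\nabla p(\varrho)=0,\qquad \curl v=0 .
\end{equation}
The equation of state $p$ is smooth, with positive speed of sound $c=\sqrt{p'}$. We fix a background density $\bar\varrho>0$, normalize $c(\bar\varrho)=1$, and set $F(\varrho):=\int_{\bar\varrho}^{\varrho}c(z)z^{-1}\,dz$. With $r=|x|$, the data are
\begin{equation}\label{E:DATA}
F(\varrho)|_{t=0}=2\alpha\,\frac{\arctan r}{r}+f,\qquad v|_{t=0}=v_0 .
\end{equation}
Here $\alpha\in\R$ is small, and $V:=(f,v_0)$ is small and decays like $r^{-2}$. We impose no symmetry, no sign condition, and no relation between the sizes of $\alpha$ and $V$. We answer the following questions.
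\begin{itemize}
\item Exactly which of these data launch a global classical solution?
\item What does the boundary of that set of data look like, and what happens on it?
\item What happens to all the remaining data?
\end{itemize}

\subsection{Brief motivation and context}

The equations \eqref{E:EULER} violate the null condition, and small compactly supported disturbances form singularities. John \cite{Jo85} proved this for radial model equations, and Sideris \cite{Si} proved it for the Euler equations under a sign condition. The mechanism was described by Alinhac \cite{Al99}, Christodoulou \cite{Ch}, and Christodoulou--Miao \cite{CM}. Klainerman--Wang--Yang--Yu \cite{KWYY} recently showed, for polytropic gases, that all sufficiently small multiples of a given nonzero compactly supported irrotational datum form a shock.

Global solutions require some form of expansion. Grassin \cite{Gr} and Chen--El-Katri--Hu--Shen \cite{CEHS} obtained them from expanding initial velocities. Near a constant state, Wang \cite{Wa} constructed future-global solutions in the exterior of a sound cone, and Yu \cite{Yu} constructed future-global solutions from prescribed asymptotic profiles.

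The work closest to this one is that of Abbrescia--Speck--Yu \cite{ASY}, who discovered the role of the $1/r$ tail and introduced the data \eqref{E:DATA}. They assume that $V$ is spherically symmetric and of size at most $|\alpha|^{1+}$. For one sign of $\alpha$, they prove global existence to the future and past \cite[Theorem 1.3]{ASY}. For the other sign, they prove shock formation and construct the unique maximal globally hyperbolic development \cite[Theorem 1.1]{ASY}. In the space of pairs $(\alpha,V)$, their radial data fill two thin cusps around the $\alpha$-axis.

\subsection{Description of the main theorem}

Set $\sigma:=1+\bar\varrho\,c'(\bar\varrho)$. Genuine nonlinearity at $\bar\varrho$ means that $\sigma\ne0$. As in \cite{ASY}, we assume\footnote{If $\sigma<0$, the same proof applies. One reverses the signs of $\alpha$, of the quantities $\Rad$ and $P$ defined below, and of the integral in \eqref{E:M0}, and one replaces $\sigma$ by $|\sigma|$ in the lifespan bound.} that $\sigma>0$. Here is a rough version of our result. The precise version is Theorem~\ref{T:MAIN}.

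\begin{theorem}[Rough version of the main theorem]\label{T:ROUGH}
There is a Lipschitz function $\m_+$, defined for all small $V$, such that the following hold for all small $\alpha$.
\begin{enumerate}
\item (Exact threshold). The solution with data \eqref{E:DATA} is smooth for all $t\ge0$ \textbf{if and only if} $\alpha\ge\m_+(V)$.
\item (Shock formation). If $\alpha<\m_+(V)$, then the gradient of the solution blows up at a finite time $\Tm$, while the solution stays small. Moreover, $\ln\Tm\ge\frac{9}{10\sigma}(\m_+(V)-\alpha)^{-1}$.
\item (Positivity). $\m_+(0)=0$, and $\m_+(V)>0$ for all $V\neq0$.
\item (Location of the threshold). $\m_+(V)=\m_0(V)+O\big(\|V\|^2\ln\frac1{\|V\|}\big)$, where
\begin{equation}\label{E:M0}
\m_0(V):=\sup_{q\in\R,\ \omega\in\mathbb S^2}\ \frac{1+q^2}{4\pi}\int_{\{x\cdot\omega=q\}}\big(\Delta f+\omega\cdot\nabla\dv v_0\big)\,dS .
\end{equation}
\item (The entire spacetime). The solution is smooth on all of $\R^{1+3}$ if and only if
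\[
\alpha\ge\max\{\m_+(f,v_0),\,\m_+(f,-v_0)\}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}[Comparison with earlier results]
Since $0\le\m_+(V)\le C\|V\|$, the two cusps of \cite{ASY} lie on opposite sides of the threshold. Theorem~\ref{T:ROUGH} also decides every case between them, without symmetry. This includes the data on the threshold and arbitrarily close to it, where the sign of the linear radiation field does not determine the outcome. By Point 3, every small nonconstant global flow in this class has $\alpha>0$. In particular, every nonzero compactly supported datum in a fixed ball forms a shock; compare \cite{KWYY}.
\end{remark}

\begin{remark}[What we do not prove]
We assume smallness of $20$ derivatives of the data, whereas \cite{ASY} needs two or three. Below the threshold, we follow the solution only to its first singular time, so we do not extend the results of \cite{ASY} on maximal developments. We do not treat vorticity.
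\end{remark}

\subsection{A brief overview of the analysis}

Let $\phi$ be the velocity potential. Near the sound cone, $y:=\sigma\p_r^2(r\phi)$ approximately solves $dy/d\ln t=-y^2$ along outgoing rays; see H\"ormander \cite[Chapter 6]{Ho}. We call a solution \emph{tame} as long as $y\ge-\kappa$, where $\kappa$ is a small fixed number. The proof has three parts.

\emph{Tame solutions persist} (Sect.~\ref{S:TAME}). Their energies grow at most like a small power of $t$. Here we use Klainerman's vectorfields \cite{Kl} and the hierarchy of transport and energy estimates of Lindblad \cite{Li}.

\emph{All other solutions form shocks} (Sect.~\ref{S:SHOCK}). The results of \cite{Ch,CM} assume a constant state outside a cone, so we give a direct proof. We apply the Landau--Whitham correction of the characteristics \cite{Wh} to the potential, as a contact transformation. It plays the role of Alinhac's blowup system \cite{Al99}, and it loses no derivatives. The energy estimate uses Christodoulou's observation \cite{Ch} that compression produces a coercive spacetime integral, together with a variant of Alinhac's ghost weight \cite{Al01}. Energy estimates that do not degenerate at the shock were obtained in another setting by Shkoller--Vicol \cite{SV}.

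\emph{Tameness is monotone in the data} (Sect.~\ref{S:COMPARISON}). An arbitrarily small negative value of the nonlinear radiation field causes a shock. For this reason, an approximate formula for that field cannot produce an exact threshold. We estimate its \emph{derivative with respect to the data} instead, by including differentiation in a parameter among the commutator fields. This derivative is close to the linear radiation field of the variation, which is positive if the variation increases $\alpha$. At distance $q$ from the cone, the main term and the error both decay like $q^{-2}$, so no loss in $q$ can be afforded.

\subsection{The equation for the potential}

Let $h(\varrho):=\int_{\bar\varrho}^\varrho c^2(z)z^{-1}dz$. Setting $v=\nabla\phi$ and $h(\varrho)=-\p_t\phi-\frac12|\nabla\phi|^2$ turns \eqref{E:EULER} into
\begin{equation}\label{E:WAVE}
\tB\phi=0,\qquad \tB:=\Box-H^{ij}(\p\phi)\p_i\p_j,\qquad \Box:=\p_t^2-\Delta .
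\end{equation}
Here $\p=(\p_0,\dots,\p_3)=(\p_t,\nabla)$ and $H^{00}=0$. For $i,j\ge1$, we have $H^{0i}=H^{i0}=-\p_i\phi$ and $H^{ij}=(c^2-1)\delta^{ij}-\p_i\phi\,\p_j\phi$. Since $c^2=1-2(\sigma-1)\p_t\phi+O(|\p\phi|^2)$, solutions also satisfy
\begin{equation}\label{E:DIV}
\Box\phi=\p_t\big[Q(\p\phi)\big]+\widetilde H^{ij}(\p\phi)\p_i\p_j\phi,\qquad Q(\p\phi):=-|\nabla\phi|^2-(\sigma-1)(\p_t\phi)^2,
\end{equation}
where $\widetilde H$ is smooth and vanishes to second order at $0$.

\section{Data, conventions for constants, and linear estimates}

\subsection{Conventions}

We write $\jb z=(1+|z|^2)^{1/2}$, $\omega=x/r$, $q=r-t$ and $\tau=\jb{t+r}$, and we work in $\{t\ge0\}$. We choose small constants $\delta$, $\kappa$, $\epsilon_0$ in this order, each sufficiently small in terms of the previous ones. We set $\nu:=7\delta$, and $\epsilon$ denotes any number in $(0,\epsilon_0]$.

Constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, may depend on $p$, $\bar\varrho$, $\delta$ and $\kappa$. Constants denoted by $C_0$ depend only on $p$ and $\bar\varrho$. Both kinds may change from line to line.

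\subsection{Data at time $0$}\label{SS:DATA}

Let $\mathcal V$ be the space of smooth $V=(f,v_0)$ such that $\curl v_0=0$ and $\jb x^{2+|\beta|}\nabla^\beta V$ is bounded for every multi-index $\beta$. For a datum $\dat=(\alpha,V)\in\R\times\mathcal V$, we set
\[
\|V\|:=\sum_{|\beta|\le20}\sup_x\,\jb x^{2+|\beta|}|\nabla^\beta V|,\qquad\|\dat\|:=|\alpha|+\|V\|.
\]
Write $v_0=\nabla g$ with $g=O(\jb x^{-1})$. We fix the additive constant in the potential by $\phi|_{t=0}=\pi\alpha+g$. Let $\phi_1$ solve $\Box\phi_1=0$ with data $(\pi\alpha+g,\,-F(\varrho)|_{t=0})$, so that $\phi_1$ is linear in $\dat$. We set
\[
w:=\phi-\phi_1 .
\]

We use the standard local theory; see \cite[Chapter 6]{Ho} and \cite[Chapter 2]{Ma}. There is a unique smooth solution on a maximal interval $[0,\Tm)$, and each $\jb x^{|\beta|}\p^\beta\p w$ is continuous in $t$ with values in $L^2$. If $\Tm<\infty$, then $\nabla(\varrho,v)$ is unbounded. The time $\Tm$ is lower semicontinuous in $\dat$. Before $\Tm$, the solution depends continuously on $\dat$ in $C^2_{\rm loc}$, and smoothly on parameters. We call $\dat$ \emph{future-global} if $\Tm=\infty$.

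From now on, $\|\dat\|\le\epsilon$. We embed $\dat$ in a family $\dat+\lambda\epsilon\mathbf e$ with $\|\mathbf e\|\le1$. All functions, including their $\lambda$-derivatives, are evaluated at $\lambda=0$.

\subsection{Vectorfields and pointwise estimates}

Let $Z$ denote any of
\[
\p_i,\qquad x^i\p_j-x^j\p_i,\qquad t\p_i+x^i\p_t,\qquad t\p_t+x\cdot\nabla,\qquad \p_\lambda .
\]
For a product $Z^I$ of $|I|$ such fields, let $k(I)$ be the number of factors that are not translations. We set
\[
|u|_{n,k}:=\sum_{|I|\le n,\ k(I)\le k}|Z^Iu|,\qquad |u|_n:=|u|_{n,n}.
\]
Recall that $[Z,\Box]$ is a constant multiple of $\Box$ and that $[Z,\p_i]$ is a constant combination of translations. Let $\bar\p$ denote $\p_t+\p_r$ and the unit angular derivatives. Klainerman's inequalities \cite{Kl}, \cite[Chapter 6]{Ho} give
\begin{equation}\label{E:KS}
\jb q|\p u|+\tau|\bar\p u|\le C_0|u|_1,\qquad \tau|u(t,x)|\le C_0\big\||u|_2(t,\cdot)\big\|_{L^2}.
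\end{equation}
Since $h=F+O(F^2)$, equation \eqref{E:WAVE} shows that
\begin{equation}\label{E:WDATA}
|w|_{16}+\jb r|\p w|_{16}\lesssim\epsilon^2\jb r^{-1}\qquad\text{at }t=0 .
\end{equation}
The next estimate goes back to John \cite{Jo79} and Asakura \cite{As}.

\begin{lemma}[Pointwise bounds for the wave equation]\label{L:JOHN}
Fix $\gamma>0$. Assume that $|u|+\jb r|\p u|\le\jb r^{-\gamma}$ at $t=0$. Assume that $|\Box u|\le G(t+r,q)$ in the past light cone of a given point, where $\int_{-a}^aG(a,b)\,db\le\jb a^{-1-\gamma}$. Then at that point,
\[
|u|\lesssim
\begin{cases}
\tau^{-\gamma},&\gamma<1,\\
\tau^{-1}\ell,&\gamma=1,\\
\tau^{-1}\jb q^{1-\gamma},&\gamma>1,
\end{cases}
\qquad\text{where }\ell:=1+\ln\frac{\tau}{\jb q}.
\]
\end{lemma}

\begin{proof}
The mean of a radial function $\zeta(|x'|)$ over the sphere $|x'-x|=t$ is $\frac1{2rt}\int_{|q|}^{t+r}a\zeta(a)\,da$. Insert this into the formulas of Kirchhoff and Duhamel, using the variables $a=t'+|x'|$ and $b=|x'|-t'$ in the latter. This bounds $|u|$ by a constant times the average of $\jb a^{-\gamma}$ over $[|q|,t+r]$, which gives the claim.
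\end{proof}

\subsection{The linear solution and its radiation field}

We will use the following identities, in which $\Delta_\omega$ is the Laplacian on $\mathbb S^2$:
\begin{equation}\label{E:FLATRAY}
(\p_t+\p_r)(\p_t-\p_r)(ru)=r\Box u+r^{-1}\Delta_\omega u,\qquad(\p_t-\p_r)(ru)=2r\p_tu+O(|u|_1).
\end{equation}

\begin{lemma}[Estimates for $\phi_1$]\label{L:LIN}
We have
\begin{gather}
|\p\phi_1|_{16}\lesssim\epsilon\tau^{-1},\qquad|\p^2\phi_1|_{16}\lesssim\epsilon\big(\tau^{-1}\jb q^{-2}+\tau^{-2}\big),\label{E:LIN1}\\
|\phi_1|_{16}\lesssim\epsilon\tau^{-1}\big(1+\max(q,0)+\ln\tau\big)\qquad\text{if }r\ge\jb t/2 .\label{E:LIN0}
\end{gather}
For $t\ge2\jb q$ and $j=0,1$, we have $|\p_\lambda^j(r\p_t^2\phi_1-\Rad[\dat])|\lesssim\epsilon/t$, where
\begin{equation}\label{E:RAD}
\Rad[\dat](q,\omega):=\frac{\alpha}{1+q^2}-\frac1{4\pi}\int_{\{x\cdot\omega=q\}}\big(\Delta f+\omega\cdot\nabla\dv v_0\big)\,dS .
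\end{equation}
Moreover, $\jb q^2|\Rad[\dat]|\le C_0\|\dat\|$ and $\inf_{q,\omega}\jb q^2\Rad[\dat]=\alpha-\m_0(V)$.
\end{lemma}

\begin{proof}
Write $\phi_1=\phi_1^\alpha+\phi_1^V$ by linearity. With $\arccot:=\frac\pi2-\arctan$, we have
\begin{equation}\label{E:EXPLICIT}
\phi_1^\alpha=\frac\alpha r\int_{t-r}^{t+r}\arccot z\,dz=\frac\alpha{2\pi}\int_{\mathbb S^2}\arccot(t+x\cdot\omega')\,d\omega' .
\end{equation}
For $r\ge\jb t/2$, the bounds for $\phi_1^\alpha$ follow from the first formula and $|q|_n\lesssim\jb q$. For $r\le\jb t/2$, the second formula gives $|\p^\beta\phi_1^\alpha|\lesssim|\alpha|\tau^{-1-|\beta|}$. Next, apply Lemma~\ref{L:JOHN} to $Z^I\p^j\phi_1^V$ with $\gamma=1+j$ and $j=0,1,2$. This gives
\begin{equation}\label{E:LINV}
|\phi_1^V|_{16}\lesssim\epsilon\tau^{-1}\ell,\qquad|\p\phi_1^V|_{16}\lesssim\epsilon\tau^{-1}\jb q^{-1},\qquad|\p^2\phi_1^V|_{16}\lesssim\epsilon\tau^{-1}\jb q^{-2}.
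\end{equation}
Thus \eqref{E:LIN1} and \eqref{E:LIN0} hold.

By \eqref{E:FLATRAY} with $u=\p_\lambda^j\p_t\phi_1$, the function $r\p_tu$ converges at the rate $\epsilon/t$ as $t\to\infty$ with $(q,\omega)$ fixed. For $\phi_1^\alpha$, we read off the limit from \eqref{E:EXPLICIT}. The free wave $\p_t^2\phi_1^V$ has data $(\dv v_0,-\Delta f)$. Letting $t\to\infty$ in Kirchhoff's formula gives the integral in \eqref{E:RAD}; this is Friedlander's formula \cite[Section 6.2]{Ho}. The last two claims follow from \eqref{E:RAD}.
\end{proof}

\section{Nonlinear geometric optics in the wave zone}

In $\{t\ge1,\ |q|\le t/2\}$ we use the coordinates $(s,q,\omega)$, where $s:=\ln t$. Thus $\p_s=t(\p_t+\p_r)$ and $\p_q=\p_r$. Let $\Gamma_0:=\p_s$, and let $\Gamma_1,\Gamma_2,\Gamma_3$ be the spatial rotations, so that $\Delta_\omega=\sum_{a\ge1}\Gamma_a^2$. The symbol $\Gamma$ denotes any $\Gamma_a$ or $\p_q$. We set
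\[
U:=r\phi,\qquad y:=\sigma U_{qq},\qquad\mathcal L:=\p_s+\sigma U_q\p_q .
\]
We call the integral curves of $\mathcal L$ \emph{rays}. Note that $|\Gamma^I(ru)|\lesssim t|u|_{|I|}$ for every function $u$.

A \emph{moderate coefficient} is a smooth function of $(s,q,\omega,U,\Gamma U)$ of the following kind. It is defined when $t$ is large and $B:=2+|q|+|U|+|\Gamma U|\le t^{1/2}$, and it is bounded by $B^{C_0}$ together with its partial derivatives of order at most $20$.

\begin{lemma}[The wave operator near the cone]\label{L:FORM}
Let $\hat u=ru$, $\hat\omega=(-1,\omega)$ and $(m^{ab})=\mathrm{diag}(1,-1,-1,-1)$. Then
\begin{equation}\label{E:FRAME}
r\p_iu=\hat\omega_i\hat u_q+O\big(t^{-1}|\Gamma^{\le1}\hat u|\big),\qquad r\p_i\p_ju=\hat\omega_i\hat\omega_j\hat u_{qq}+O\big(t^{-1}|\Gamma^{\le2}\hat u|\big).
\end{equation}
There are moderate coefficients $e^{ab}=e^{ba}$, $e^a$, $e'$, $e''$ such that
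\begin{equation}\label{E:FORM}
tr\,\tB u=-2\mathcal L\hat u_q+t^{-1}\Big[(m^{ab}+t^{-1}e^{ab})\Gamma_a\Gamma_b\hat u+e^a\Gamma_a\hat u_q+e'\hat u_{qq}+e''\cdot(\hat u,\Gamma\hat u)\Big].
\end{equation}
\end{lemma}

\begin{proof}
We have $r\p_iu=(\hat\omega_i\p_q+t^{-1}D_i)\hat u$, where $D_i$ is a first-order operator in the $\Gamma_a$ whose coefficients are smooth functions of $(q/t,\omega)$. Applying this twice gives \eqref{E:FRAME}. It also shows that the coefficient of $\Gamma_a\Gamma_b\hat u$ in $r\p_i\p_ju$ carries a factor $t^{-2}$. Next,
\[
tr\,\Box u=-2\hat u_{sq}+t^{-1}\big(\hat u_{ss}-\hat u_s-t^2r^{-2}\Delta_\omega\hat u\big).
\]
By Taylor's theorem, $tH^{ij}$ is moderate, and
\[
H^{ij}\hat\omega_i\hat\omega_j=2\p_r\phi+c^2-1-(\p_r\phi)^2=2\sigma t^{-1}U_q+t^{-2}\cdot(\text{a moderate coefficient}).
\]
Together these facts give \eqref{E:FORM}.
\end{proof}

\begin{definition}[Wave zone and tame data]
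The \emph{wave zone} is
\[
\zone:=\{\jb q\le\epsilon t^\nu\}=\{t\ge t_0(q)\},\qquad t_0(q):=(\jb q/\epsilon)^{1/\nu}.
\]
We say that $\dat$ is \emph{tame up to time $T$} if $T<\Tm$ and $y\ge-\kappa$ on $\zone\cap\{t\le T\}$.
\end{definition}

We record two consequences of the definition:
\begin{equation}\label{E:ZONE}
t^{-1/2}\le\epsilon^3\jb q^{-3}\quad\text{if }t\ge t_0(q),\qquad\qquad\tau^\nu\lesssim\jb q/\epsilon\quad\text{if }t\le t_0(q).
\end{equation}

\section{A priori estimates for tame solutions}\label{S:TAME}

\subsection{The commuted equations}

\begin{lemma}\label{L:COMM}
Assume that $|\p\phi|_8\le\kappa$. Let $|I|=n\le16$, $k(I)\le k$, and $n':=\lceil n/2\rceil$. Then
\begin{align}
|\tB Z^I\phi|&\le C_0|\p^2\phi|\,|\p\phi|_{n,k}+C|\p\phi|_{n'}\big(|\p\phi|_{n,k-1}+|\p\phi|_{n-1}\big),\label{E:COMMA}\\
|\tB Z^Iw|&\le C_0|\p^2\phi|\,|\p w|_{n,k}+C|\p\phi|_{n'}\big(|\p w|_{n,k-1}+|\p w|_{n-1}+\epsilon\tau^{-1}\jb q^{-1}\big),\label{E:COMMB}\\
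|\tB Z^Iw|&\le C\jb q^{-1}|\p\phi|_{n'}\big(|\p w|_n+\epsilon\tau^{-1}\big).\label{E:COMMC}
\end{align}
Terms with a negative index are absent. The second product in \eqref{E:COMMA} is absent if $n\le1$. For a given $n$, it suffices to assume that $|\p\phi|_{n'}\le\kappa$.
\end{lemma}

\begin{proof}
The function $\tB Z^I\phi$ is a constant combination of terms $Z^J[H(\p\phi)]\,\p^2Z^K\phi$. Here $J$ and $K$ are disjoint subwords of $I$, $K\neq I$, and every translation in $I$ belongs to $J$ or to $K$. By the chain rule, $|Z^J[H(\p\phi)]|\le C_0|\p\phi|_{|J|,k(J)}$. There are three cases.
\begin{itemize}
\item If $K$ is empty, or is $I$ with one translation deleted, then the term is at most $C_0|\p^2\phi||\p\phi|_{n,k}$.
\item If $K$ is nonempty and is $I$ with one other field deleted, then the term is at most $C_0|\p\phi|_1|\p\phi|_{n,k-1}$.
\item Otherwise, the term is at most $C_0|\p\phi|_{|J|}|\p\phi|_{|K|+1}$. Both indices are at most $n-1$, and the smaller one is at most $n'$.
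\end{itemize}
This proves \eqref{E:COMMA}. Next, $\tB Z^Iw=\tB Z^I\phi+H^{ij}\p_i\p_jZ^I\phi_1$. In each term above, write $\phi=w+\phi_1$ in the factor with more derivatives. Then \eqref{E:COMMB} and \eqref{E:COMMC} follow from \eqref{E:LIN1} and the bound $|\p^2Z^K\phi|\lesssim\jb q^{-1}|\p\phi|_{|K|+1}$.
\end{proof}

\subsection{The main a priori estimates}

Set $E_{n,k}(t):=\big\||\p w|_{n,k}(t,\cdot)\big\|_{L^2}$ and $E_n:=E_{n,n}$.

\begin{proposition}[Estimates for tame solutions]\label{P:TAME}
If $\dat$ is tame up to time $T$, then for $0\le t\le T$,
\begin{gather}
E_{16}\le\epsilon\jb t^\delta,\qquad|\p\phi|\lesssim\epsilon\tau^{-1},\qquad|\p^2\phi|\le C_0\kappa\tau^{-1},\label{E:TAME1}\\
|\p\phi|_{14}\lesssim\epsilon\tau^{-1+\delta},\qquad|w|_{13}+\jb q|\p w|_{12}\lesssim\epsilon^2\tau^{-1+3\delta},\label{E:TAME2}\\
|\p\phi|_{12}\lesssim\epsilon\tau^{-1}\qquad\text{where }t\le t_0(q).\label{E:TAME3}
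\end{gather}
Each point of $\zone$ lies on a unique ray. This ray enters through $\p\zone$ and does not leave. In $\zone$, we have $y\le C\epsilon$ and
\begin{equation}\label{E:RICCATI}
|\phi|_{13}\lesssim t^{-1+\nu},\qquad\mathcal Ly=-y^2+R,\qquad|R|+|\p_qR|+|\p_\lambda R|\le t^{-7/8}.
\end{equation}
\end{proposition}

\begin{proof}
We take $E_{16}\le\epsilon\jb t^\delta$ as a bootstrap assumption. It holds strictly at $t=0$ by \eqref{E:WDATA}.

\step{Crude pointwise estimates}
The first bound in \eqref{E:TAME2} follows from \eqref{E:KS} and \eqref{E:LIN1}. Hence $|\Box w|_{13}\lesssim\epsilon^2\tau^{-2+2\delta}\jb q^{-1}$. Lemma~\ref{L:JOHN} with $\gamma=1-3\delta$ and \eqref{E:KS} give the rest of \eqref{E:TAME2}. Then \eqref{E:TAME3} follows from \eqref{E:ZONE} and \eqref{E:LIN1}. The bound on $|\phi|_{13}$ in $\zone$ follows from \eqref{E:LIN0}.

\step{Transport along rays}
On $\p\zone$ we have $|U_q|\lesssim\epsilon$, while the function $\epsilon t^\nu$ has $s$-derivative $\nu\jb q\ge\nu$. Rays therefore cross $\p\zone$ only inwards. By \eqref{E:FORM}, in $\zone$ we have
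\begin{equation}\label{E:TRANSPORT}
\big|\mathcal L\,\p_q(rZ^I\phi)\big|\le t^2|\tB Z^I\phi|+t^{-7/8},\qquad|I|\le8 .
\end{equation}
Taking $u=\phi$ in \eqref{E:FORM} and applying $\p_q$ gives the equation for $y$ in \eqref{E:RICCATI}. The remainder $R$ and its first derivatives are $O(t^{-1+C_0\nu})$.

Now integrate from $\p\zone$, using \eqref{E:TAME3} and \eqref{E:ZONE}. We obtain $|U_q|\lesssim\epsilon$ and $y\le C\epsilon$. By tameness, $|y|\le\kappa$. With \eqref{E:FRAME} and \eqref{E:TAME3}, this proves the pointwise bounds in \eqref{E:TAME1}.

\step{Improved low-order estimates}
Let $N_{n,k}(t):=\sup_x\tau|\p\phi|_{n,k}$ and $N_n:=N_{n,n}$. For $1\le n\le8$, the estimates \eqref{E:TAME3}, \eqref{E:TRANSPORT}, \eqref{E:FRAME} and \eqref{E:COMMA} give
\[
N_{n,k}(t)\le C\epsilon+\int_0^t\Big[C_0\kappa N_{n,k}+CN_{n-1}(N_{n,k-1}+N_{n-1})\Big]\frac{dt'}{\jb{t'}} .
\]
Gr\"onwall's inequality and induction on $(n,k)$, in lexicographic order, yield $N_8\lesssim\epsilon\jb t^{C_0\kappa}$.

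\step{Energy estimates}
We have $|\p[H(\p\phi)]|\le C_0\kappa\jb t^{-1}$ and $\|\tau^{-2}\jb q^{-1}\|_{L^2}\lesssim\jb t^{-1}$. The energy inequality for $\tB$ with multiplier $\p_t$, together with \eqref{E:COMMB}, gives for $n\le16$
\[
E_{n,k}(t)\le C\epsilon^2+\int_0^t\Big[C_0\kappa E_{n,k}+CN_8\,(E_{n,k-1}+E_{n-1}+\epsilon)\Big]\frac{dt'}{\jb{t'}} .
\]
The same induction yields $E_{16}\lesssim\epsilon^2\jb t^{C_0\kappa}$. Since $C_0\kappa\le\delta$, this strictly improves the bootstrap assumption.
\end{proof}

By \eqref{E:TAME1}, a datum that is tame up to every time $T<\Tm$ is future-global.

\section{Shock formation}\label{S:SHOCK}

In this section, we show that a solution which comes close to losing tameness forms a shock soon afterwards.

\begin{proposition}[Shock formation]\label{P:SHOCK}
Assume that $\dat$ is tame up to time $T$, and that $y\le-\kappa/2$ at some point of $\zone\cap\{t=T\}$. Then $\Tm\le e^{3/\kappa}T$. Moreover, $|\p\phi|\le T^{-1/2}$ on $[T,\Tm)\times\R^3$.
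\end{proposition}

\begin{proof}
We take $\mathbf e=0$ and translate $s$, so that now $s=\ln(t/T)$. Set $s_*:=3/\kappa$ and $M:=e^{s_*}$. Since $T\ge\epsilon^{-1/\nu}$, every fixed positive power of $T$ is large compared with the constants $C$.

Fix any $s_1\in(0,s_*]$ such that $Te^{s_1}<\Tm$. We work in $\{0\le s\le s_1\}$, and our estimates are uniform in $s_1$. Let $\Lambda$ be any number in $[T^\nu,T^{\nu_0}]$. The small constant $\nu_0\le1/8$ is fixed in Step 3 and does not depend on $\delta$, so we may assume that $\nu\ll\nu_0$.

\step{Step 1: The exterior region}
Let $\mathcal E:=\{t\ge T,\ q\ge\Lambda t/T\}$. Let $E^{\rm ext}(t)$ be the $L^2$ norm of $|\p w|_{16}$ on the time-$t$ slice of $\mathcal E$. Then $E^{\rm ext}(T)\le\epsilon T^\delta$. We make the bootstrap assumption $E^{\rm ext}\le T^\delta$.

Sobolev embedding on $[r,r+1]\times\mathbb S^2$ gives $r|\p\phi|_{13}\lesssim T^\delta$ in $\mathcal E$. The propagation speeds in $\mathcal E$ are therefore less than $1+\Lambda/T$. So the lateral boundary of $\mathcal E$ is spacelike, and the energy flux through it has the favorable sign. By \eqref{E:COMMC},
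\[
E^{\rm ext}(t)\lesssim\epsilon T^\delta+T^\delta\int_T^t\big(\Lambda^{-1}E^{\rm ext}+\Lambda^{-1/2}\big)\frac{dt'}{t'} .
\]
This improves the bootstrap assumption. The past light cone of a point with $q\ge M\Lambda$ lies in $\mathcal E\cup\{t\le T\}$, so Lemma~\ref{L:JOHN} gives $|w|_{12}\lesssim\tau^{-1+3\delta}$ at such a point. We conclude that
\begin{equation}\label{E:FRONT}
|\Gamma^{\le12}U|\lesssim\Lambda,\qquad|U_q|+\Lambda|U_{qq}|\lesssim T^\delta\qquad\text{for }M\Lambda\le q\le3M\Lambda .
\end{equation}
Also, Proposition~\ref{P:TAME} and \eqref{E:LIN0} give
\begin{equation}\label{E:BOTTOM}
|\Gamma^{\le12}U|\lesssim\Lambda,\qquad|U_q|\lesssim\epsilon,\qquad|y|\le\kappa\qquad\text{for }s=0,\ |q|\le3M\Lambda .
\end{equation}

\step{Step 2: A contact transformation}
We introduce a new coordinate $\xi$ in place of $q$, and a new unknown $W(s,\xi,\omega)$:
\[
\xi:=q-\sigma sU_q,\qquad W:=U-\tfrac12\sigma sU_q^2 .
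\]
When acting on $W$, the fields $\Gamma_a$ are taken at fixed $\xi$, and $\Gamma$ includes $\p_\xi$ in place of $\p_q$. Computing $dW$, we find
\begin{equation}\label{E:CONTACT}
W_\xi=U_q,\qquad W_s=U_s+\tfrac12\sigma U_q^2,\qquad\Gamma_aW=\Gamma_aU\quad(a\ge1).
\end{equation}
Consequently,
\[
q=\xi+\sigma sW_\xi,\qquad\mu:=\frac{\p q}{\p\xi}=1+\sigma sW_{\xi\xi}=\frac1{1-sy},\qquad\mathcal LU_q=\mu^{-1}W_{s\xi} .
\]
Let $p_a:=\Gamma_aW-\frac12\delta_{a0}\sigma W_\xi^2$, which equals $\Gamma_aU$. By the chain rule,
\[
\mu U_{qq}=W_{\xi\xi},\qquad\mu\,\Gamma_aU_q=\p_\xi p_a,\qquad\mu\,\Gamma_b\Gamma_aU=\mu\,\Gamma_bp_a-\Gamma_b(\sigma sW_\xi)\,\p_\xi p_a .
\]
Now take $u=\phi$ in \eqref{E:FORM} and multiply by $\mu$. We obtain an equation with no negative powers of $\mu$:
\begin{equation}\label{E:WEQ}
2W_{s\xi}=T^{-1}\big[\mu A^{ab}\Gamma_a\Gamma_bW+\mathcal M\big],\qquad A^{ab}:=e^{-s}(m^{ab}+t^{-1}e^{ab}).
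\end{equation}
Here $e^{ab}$ is a smooth function of $(s,\xi,\omega,W,\Gamma W)$, and $\mathcal M$ is a smooth function of $(s,\xi,\omega,W,\Gamma W,\Gamma W_\xi)$. Both are polynomially bounded in their arguments, together with their derivatives.

\step{Step 3: Bootstrap assumptions}
For $s_2\le s_1$, let
\[
\mathcal D:=\{0\le s\le s_2,\ -4\Lambda+s\le\xi\le2M\Lambda\}\times\mathbb S^2 .
\]
We define $q(s,\xi,\omega)$ on $\mathcal D$ by continuation from $q=\xi$ at $s=0$. By \eqref{E:FRONT}--\eqref{E:CONTACT}, there is an absolute constant $C_1\ge1$ such that
\begin{equation}\label{E:BDRY}
|\Gamma^{\le11}W|\le\Lambda^{C_1}\qquad\text{on the faces }\{s=0\}\text{ and }\{\xi=2M\Lambda\}.
\end{equation}
Set $B:=\Lambda^{C_1+2}$. We assume that on $\mathcal D$,
\begin{equation}\label{E:BA}
0<\mu\le6,\qquad|\Gamma^{\le8}W|\le B .
\end{equation}
The solution is smooth for $s\le s_1$, so $y$ is finite there and $\mu=(1-sy)^{-1}$ cannot reach $0$. By the implicit function theorem, we can therefore continue up to $s_2=s_1$ once we improve the two upper bounds in \eqref{E:BA}. We fix $\nu_0$ so small that every power $B^{C_0}$ occurring below is at most $T^{1/8}$.

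From \eqref{E:WEQ} and \eqref{E:BA},
\begin{equation}\label{E:FROZEN}
|\Gamma^{\le6}W_{s\xi}|\lesssim T^{-7/8}.
\end{equation}
Let $y_0(\xi,\omega):=y|_{s=0}$. Integrating in $s$, we get
\begin{equation}\label{E:MU}
\mu=1+sy_0+O(T^{-7/8}),\qquad\mu_s=y_0+O(T^{-7/8}),\qquad|q-\xi|\lesssim1 .
\end{equation}
Since $|y_0|\le\kappa$, this improves the bound on $\mu$ to $\mu\le5$. It also gives
\begin{equation}\label{E:COERCIVE}
2\mu-\mu_s\ge\kappa/8 .
\end{equation}
Indeed, this is clear if $\mu\ge\frac12$. If $\mu\le\frac12$, then $y_0\le-\kappa/6+O(T^{-7/8})$.

\step{Step 4: The energy estimate}
Let $u=\Gamma^IW$ with $|I|\le10$. Commuting \eqref{E:WEQ} gives
\begin{equation}\label{E:UEQ}
-2Lu_\xi+T^{-1}\mu A^{ab}\Gamma_a\Gamma_bu=T^{-1}G,\qquad L:=\p_s+T^{-1}Y .
\end{equation}
Here $Y$ is a combination of the fields $\Gamma$ that does not depend on $I$. It collects the top-order terms that contain $\p_\xi$, and its coefficients and their first derivatives are $O(B^{C_0})$. In each remaining term, at most one factor carries more than $7$ derivatives of $W$. Hence $|G|\le B^{C_0}(1+|\Gamma^{\le11}W|)$.

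Set
\[
\beta:=T^{-1/4},\qquad X:=L-\beta\p_\xi,\qquad\Theta:=e^{\xi/\Lambda-s}.
\]
Note that $C^{-1}\le\Theta\le C$ on $\mathcal D$. Define the vectorfield
\[
J:=-(Lu)^2\p_\xi+\beta u_\xi^2L+T^{-1}\mu A^{ab}\big(\Gamma_bu\,Xu\;\Gamma_a-\tfrac12\Gamma_au\,\Gamma_bu\;X\big).
\]
The fields $\Gamma$ are divergence-free for the measure $ds\,d\xi\,d\omega$. Multiply \eqref{E:UEQ} by $\Theta Xu$, and write $|\Omega u|^2:=\sum_{a\ge1}(\Gamma_au)^2$. We find
\begin{equation}\label{E:DIVJ}
\Theta^{-1}\dv(\Theta J)=\Lambda^{-1}(Lu)^2+\beta u_\xi^2+\tfrac12T^{-1}e^{-s}(2\mu-\mu_s)|\Omega u|^2+\mathrm{Err},
\end{equation}
where
\[
|\mathrm{Err}|\lesssim T^{-1}B^{C_0}\big(|G|+|\Gamma u|\big)\big(|u_s|+|Lu|+|Xu|\big)+T^{-1}\beta B^{C_0}|\Gamma u|^2 .
\]
The third term in \eqref{E:DIVJ} is the main part of $\frac12T^{-1}\Theta^{-1}X(\Theta\mu A^{ab})\Gamma_au\,\Gamma_bu$. The first error contains the source, the commutator $[\p_\xi,L]$, the derivatives $\Gamma_a(\Theta\mu A^{ab})$, and the terms with $u_s^2$. The second error contains the remaining terms, each of which has a factor coming from $X-\p_s$, $L-\p_s$ or $t^{-1}e^{ab}$.

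Summing over all $u=\Gamma^IW$ with $|I|\le10$, define
\[
\mathfrak n^2:=\sum\big(\Lambda^{-1}(Lu)^2+\beta u_\xi^2+T^{-1}|\Omega u|^2\big).
\]
Then $|\Gamma u|\lesssim T^{1/2}\mathfrak n$ and $|u_s|+|Lu|+|Xu|\lesssim\Lambda^{1/2}\mathfrak n$. Hence $|\mathrm{Err}|\lesssim T^{-1/8}(1+\mathfrak n^2)$. By \eqref{E:COERCIVE}, the sum of the main terms in \eqref{E:DIVJ} is at least $C^{-1}\mathfrak n^2$.

Next we check the boundary terms. The outward conormal is $n=ds$ on the top face of $\mathcal D$, and $n=ds-d\xi$ on the face $\{\xi=-4\Lambda+s\}$. In both cases $n(L)$ and $n(X)$ equal $1+O(\beta)$. Writing $|\bar\Gamma u|^2:=u_s^2+|\Omega u|^2$, we have $Xu=u_s+O(\beta)(|\bar\Gamma u|+|u_\xi|)$. Since $0<\mu\le6$, it follows that
\[
n(J)\ge\tfrac12\beta u_\xi^2+T^{-1}\mu\big(\tfrac14e^{-s}|\bar\Gamma u|^2-C\beta|u_\xi||\bar\Gamma u|\big)\ge0 .
\]
On the other two faces we use \eqref{E:BDRY}. The divergence theorem gives $\int_{\mathcal D}\mathfrak n^2\lesssim\Lambda^{2C_1+1}$, and hence $\|u_s\|_{L^2(\mathcal D)}\lesssim\Lambda^{C_1+1}$.

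Integrating in $s$, we bound $\Gamma^{\le10}W$ in $L^2$ on each slice of constant $s$ by $C\Lambda^{C_1+1}$. Sobolev embedding on these three-dimensional slices gives $|\Gamma^{\le8}W|\lesssim\Lambda^{C_1+1}$. This improves \eqref{E:BA}. Thus \eqref{E:BA}--\eqref{E:MU} hold with $s_2=s_1$.

\step{Step 5: Finiteness of the lifespan}
By hypothesis, $y_0\le-\kappa/2$ at some $(\xi,\omega)$ with $|\xi|\le\Lambda$. If $s_1=s_*$ were allowed, then \eqref{E:MU} would give $\mu(s_*,\xi,\omega)<0$, contradicting \eqref{E:BA}. Hence $\Tm\le MT$.

\step{Step 6: The interior region}
It remains to bound $\p\phi$ up to time $\Tm$. We use Steps 1--4 twice: first with $\Lambda=T^\nu$, which gives the bound $B$, and then with $\Lambda':=B^{10}\le T^{\nu_0}$ in place of $\Lambda$. The second application shows that $|\p\phi|\le T^{-1/2}$ for $q\ge-2\Lambda'$.

On the strip $-3\Lambda'\le\xi\le-\Lambda'/2$, we write
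\[
W(s,\xi,\omega)=W(0,\xi,\omega)+W(s,0,\omega)-W(0,0,\omega)+\int_0^s\!\!\int_0^\xi W_{s\xi}.
\]
Apply up to six of the fields $\Gamma_a$ and $\Lambda'\p_\xi$. The first term contributes $O(T^{3\delta})$, by \eqref{E:LIN0}, \eqref{E:TAME2} and \eqref{E:KS}. The next two contribute $O(B)$, by the first application. The integral contributes $O(1)$, by \eqref{E:FROZEN} for the second application.

In the variables $\xi/\Lambda'$ and $q/\Lambda'$, the transformation of Step 2 is therefore $C^5$-close to the identity on this strip. It follows that
\[
|\phi|_5+|w|_5\lesssim B/T\qquad\text{for }-2\Lambda'\le q\le-\Lambda' .
\]
Let $E^{\rm int}(t)$ be the $L^2$ norm of $|\p w|_4$ on $\{q\le-\Lambda'\}$, and assume that $E^{\rm int}\le B^3$. Applying \eqref{E:KS} with a cutoff in $q/\Lambda'$ gives $|\p\phi|_2\lesssim B^3/T$ in this region. For $u=Z^Iw$ with $|I|\le4$, the energy flux density on $\{q=-\Lambda'\}$ is $O(|\bar\p u|^2+|H||\p u|^2)=O(B^3T^{-3})$. The total flux is therefore $O(B^3)$. By \eqref{E:COMMC},
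\[
E^{\rm int}(t)\lesssim B^2+B^3\int_T^t\big(\Lambda'^{-1}E^{\rm int}+\Lambda'^{-1/2}\big)\frac{dt'}{t'} .
\]
This improves the assumption on $E^{\rm int}$. So $|\p\phi|\le T^{-1/2}$ holds for $q\le-\Lambda'$ as well.
\end{proof}

\begin{corollary}[A criterion for global existence]\label{C:CRIT}
A datum with $\|\dat\|\le\epsilon$ is future-global if and only if $y>-\kappa/2$ on $\zone\cap\{t<\Tm\}$. The future-global data form a closed subset of $\{\|\dat\|\le\epsilon\}$.
\end{corollary}

\begin{proof}
If the inequality holds, apply Proposition~\ref{P:TAME}. If it fails, apply Proposition~\ref{P:SHOCK} at the first time of failure. Now suppose that $\dat$ is a limit of future-global data. By continuous dependence, $y\ge-\kappa/2$ on $\zone\cap\{t<\Tm\}$. So $\dat$ is tame up to every time $T<\Tm$, and hence is future-global.
\end{proof}

\section{The nonlinear radiation field and the comparison principle}\label{S:COMPARISON}

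\subsection{The state of the solution on the boundary of the wave zone}

We start with the estimate in which no loss in $q$ is allowed.

\begin{lemma}[Entrance values]\label{L:ENTRANCE}
Assume that $\dat$ is tame up to time $t_0(q)$. Then at $t=t_0(q)$,
\[
\big|\p_\lambda^j\big(U_{qq}-\Rad[\dat]\big)\big|\lesssim\epsilon^2\ln(1/\epsilon)\,\jb q^{-2},\qquad j=0,1 .
\]
\end{lemma}

\begin{proof}
By \eqref{E:FRAME}, \eqref{E:ZONE} and Lemma~\ref{L:LIN}, it suffices to prove this bound for $r\p_\lambda^j\p_t^2w$. We write $w=\phi_2+\phi_3$, where $\Box\phi_2=\p_t[Q(\p\phi_1)]$ and $\phi_2$ has the same Cauchy data as $w$.

\step{The quadratic part}
By \eqref{E:LIN1}, $|\Box\phi_2|_4\lesssim\epsilon^2(\tau^{-2}\jb q^{-2}+\tau^{-3})$. Lemma~\ref{L:JOHN} with $\gamma=1$ gives $|\phi_2|_4\lesssim\epsilon^2\tau^{-1}\ell$. By \eqref{E:KS}, the function $u:=\p_\lambda^j\p_t\phi_2$ satisfies
\[
|u|_2\lesssim\frac{\epsilon^2\ell}{\tau\jb q},\qquad|\Box u|\lesssim\frac{\epsilon^2}{\tau^2\jb q^3}+\frac{\epsilon^2}{\tau^3\jb q} .
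\]
We integrate \eqref{E:FLATRAY} at fixed $(q,\omega)$, starting from $t=2\jb q$, where $r|\p u|\lesssim\epsilon^2\jb q^{-2}$. At $t=t_0(q)$, this yields
\[
|r\p_tu|\lesssim\frac{\epsilon^2}{\jb q^2}+\epsilon^2\int_{2\jb q}^{t_0(q)}\Big(\frac1{t\jb q^3}+\frac{\ell}{t^2\jb q}\Big)dt\lesssim\frac{\epsilon^2}{\jb q^2}+\frac{\epsilon^2\ln t_0(q)}{\jb q^3}\lesssim\frac{\epsilon^2\ln(1/\epsilon)}{\jb q^2}.
\]

\step{The cubic part}
Let $D:=Q(\p\phi)-Q(\p\phi_1)$. By \eqref{E:DIV}, $\phi_3=\p_t\chi_1+\chi_2$, where $\Box\chi_1=D$ with zero data, and $\Box\chi_2=\widetilde H^{ij}\p_i\p_j\phi$ with data $(0,-D|_{t=0})$. At $t=0$, we have $|D|_4\lesssim\epsilon^3\jb r^{-3}$. By \eqref{E:TAME2},
\[
|\Box\chi_1|_4\lesssim\epsilon^3\tau^{-2+4\delta}\jb q^{-1},\qquad|\Box\chi_2|_4\lesssim\epsilon^3\tau^{-3+3\delta}\jb q^{-1}.
\]
Lemma~\ref{L:JOHN}, with $\gamma=1-5\delta$ and $\gamma=2-4\delta$ respectively, gives $|\chi_1|_4+\jb q|\chi_2|_3\lesssim\epsilon^3\tau^{-1+5\delta}$. By \eqref{E:KS} and \eqref{E:ZONE}, at $t=t_0(q)$ we therefore have
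\[
r|\p^2\phi_3|_1\lesssim\epsilon^3\tau^{5\delta}\jb q^{-3}\lesssim\epsilon^2\jb q^{-2}.\qedhere
\]
\end{proof}

\subsection{Dependence of the radiation field on the data}

We return to $s=\ln t$. We label each ray by its entrance point $(t,q,\omega)=(t_0(\xi),\xi,\omega)$, with $(\xi,\omega)\in\R\times\mathbb S^2$. These labels are the same for all data in the ball $\{\|\dat\|\le\epsilon\}$. Along a ray, we set
\begin{equation}\label{E:P}
\varsigma:=\ln\frac t{t_0(\xi)},\qquad P[\dat](t,\xi,\omega):=\frac{U_{qq}}{1-\varsigma y},\qquad\text{so that}\qquad y=\frac{\sigma P}{1+\sigma\varsigma P} .
\end{equation}

\begin{proposition}[Linearization of $P$]\label{P:LIP}
There is a number $\eta=C\epsilon\ln(1/\epsilon)$ with the following properties.
\begin{enumerate}
\item As long as $\dat$ is tame, $P[\dat]$ is well-defined, $1+\sigma\varsigma P>0$, and $|\p_sP|\lesssim t^{-3/4}$.
\item Let $\|\dat\|,\|\dat'\|\le\epsilon$. Assume that all data on the segment from $\dat$ to $\dat'$ are tame up to a time $t\ge t_0(\xi)$. Then at $(t,\xi,\omega)$,
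\begin{equation}\label{E:LIP}
\big|P[\dat']-P[\dat]-\Rad[\dat'-\dat](\xi,\omega)\big|\le\eta\,\|\dat'-\dat\|\,\jb\xi^{-2}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, $\p_s$ is the derivative along a ray. Let $\mu:=\exp\int_{\ln t_0(\xi)}^sy\,ds'$. Since $|y|\le\kappa$, we have $0<\mu\le t^\kappa$. By \eqref{E:RICCATI}, $\p_s[\mu(1-\varsigma y)]=-\varsigma\mu R$. Hence, by \eqref{E:ZONE},
\begin{equation}\label{E:MUONE}
\mu(1-\varsigma y)=1+O(\epsilon^3).
\end{equation}
So $1+\sigma\varsigma P=(1-\varsigma y)^{-1}>0$, and $\sigma\p_sP=R(1-\varsigma y)^{-2}=O(t^{-3/4})$. This proves Point 1.

Let a dot denote $\p_\lambda$ at fixed $(t,\xi,\omega)$. The position $q$ of the ray satisfies $\p_s\dot q=y\dot q+\sigma\p_\lambda U_q$, and $\dot q=0$ at the entrance. Thus $|\dot q|\lesssim t^\nu$. Differentiating \eqref{E:RICCATI} gives
\[
\p_s(\mu^2\dot y)=\mu^2(\p_\lambda R+\dot q\,\p_qR)=O(t^{-3/4}).
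\]
We integrate from the entrance and use Lemma~\ref{L:ENTRANCE} and \eqref{E:ZONE}:
\[
\mu^2\dot y=\sigma\epsilon\Rad[\mathbf e](\xi,\omega)+O\big(\epsilon^2\ln(1/\epsilon)\jb\xi^{-2}\big).
\]
On the other hand, \eqref{E:MUONE} gives $\sigma\dot P=\dot y(1-\varsigma y)^{-2}=(1+O(\epsilon^3))\mu^2\dot y$. Therefore $|\epsilon^{-1}\dot P-\Rad[\mathbf e]|\le\eta\jb\xi^{-2}$. Taking $\mathbf e=(\dat'-\dat)/\|\dat'-\dat\|$ and integrating along the segment proves \eqref{E:LIP}.
\end{proof}

Suppose that $\dat$ is future-global. By Corollary~\ref{C:CRIT}, it is tame for all time. We can then define its \emph{nonlinear radiation field}
\[
P^\infty[\dat](\xi,\omega):=\lim_{t\to\infty}P[\dat](t,\xi,\omega).
\]
Since $1+\sigma\varsigma P>0$ for all $\varsigma\ge0$, we have
\begin{equation}\label{E:SIGN}
P^\infty\ge0,\qquad|P-P^\infty|\lesssim t^{-3/4},\qquad y\ge-Ct^{-3/4}\ \text{ in }\zone .
\end{equation}

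\subsection{The comparison principle}

\begin{proposition}[Comparison principle]\label{P:COMP}
Let $\|\dat\|,\|\dat'\|\le\epsilon$, and let $\dat$ be future-global. Assume that for some $d\in[0,4\epsilon]$ and all $(\xi,\omega)$,
\begin{equation}\label{E:CONE}
\jb\xi^2\big(P^\infty[\dat]+\Rad[\dat'-\dat]\big)\ge\eta\|\dat'-\dat\|-d .
\end{equation}
If $d=0$, then $\dat'$ is future-global. If $d>0$, then the lifespan of $\dat'$ satisfies $\ln\Tm\ge\frac{19}{20\sigma d}$.
\end{proposition}

\begin{proof}
Let $\dat_\theta:=\dat+\theta(\dat'-\dat)$ for $\theta\in[0,1]$. Let $T$ be the supremum of the times up to which all the $\dat_\theta$ are tame. Suppose, for a contradiction, that $T<\infty$ and $\sigma d\ln T\le\frac{19}{20}$. For $t<T$, the estimates \eqref{E:LIP}, \eqref{E:CONE} and \eqref{E:SIGN} give
\[
P[\dat_\theta]\ge P[\dat]-\theta P^\infty[\dat]-d\ge-Ct^{-3/4}-d .
\]
Hence $1+\sigma\varsigma P[\dat_\theta]\ge\frac1{40}$. By \eqref{E:P}, each $\dat_\theta$ satisfies $y\ge-C\epsilon\ge-\kappa/2$ on $\zone\cap\{t<T\}$.

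By Proposition~\ref{P:TAME}, all of these solutions extend beyond time $T$. By continuity and compactness in $\theta$, they are all tame up to a time larger than $T$. This is a contradiction.
\end{proof}

\subsection{Positivity of the tail}

\begin{proposition}[Global solutions have a positive tail]\label{P:MASS}
If $\dat=(\alpha,V)$ is future-global and $\|\dat\|\le\epsilon$, then $\alpha\ge0$. If in addition $\alpha=0$, then $V=0$.
\end{proposition}

\begin{proof}
We let $t\to\infty$ and allow constants to depend on $\epsilon$. The time-$t$ slice of $\zone$ is $\{|q|\le q_t\}$, with $q_t\sim\epsilon t^{7\delta}$. By \eqref{E:EXPLICIT}, \eqref{E:LINV} and \eqref{E:TAME2},
\[
U_q|_{q=q_t}=\pi\alpha+O(t^{-4\delta}),\qquad U_q|_{q=-q_t}=O(t^{-4\delta}).
\]
By \eqref{E:SIGN}, $U_{qq}\ge-Ct^{-3/4}$ on this slice. Hence $-Ct^{-4\delta}\le U_q\le\pi\alpha+Ct^{-4\delta}$ there, and so $\alpha\ge0$.

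Now let $\alpha=0$. In $\zone$, we then have $r|\p\phi|\lesssim t^{-4\delta}$. Everywhere, we have $r|\p\phi|\lesssim\tau^{3\delta}\jb q^{-1}$. Together these give $\|\p\phi(t)\|_{L^2}^2\lesssim t^{-\delta}$. The energy
\[
\int_{\R^3}\Big(\tfrac12\varrho|v|^2+\int_{\bar\varrho}^\varrho h(z)\,dz\Big)dx
\]
is conserved and is comparable to $\|\p\phi(t)\|^2_{L^2}$. It therefore vanishes, and so $V=0$.
\end{proof}

\section{The threshold theorem}

\subsection{Statement of the main theorem}

\begin{theorem}[The boundary between global existence and shock formation]\label{T:MAIN}
Consider \eqref{E:EULER} under a smooth equation of state with $c(\bar\varrho)=1$ and $\sigma>0$. Let $\mathcal V$ and $\|\cdot\|$ be as in Sect.~\ref{SS:DATA}. There exist $\alpha_0,\epsilon_1,C>0$ and a function
\[
\m_+:\{V\in\mathcal V:\|V\|\le\epsilon_1\}\to[0,\alpha_0/2]
\]
such that the following hold for the data \eqref{E:DATA} whenever $|\alpha|\le\alpha_0$ and $\|V\|,\|V'\|\le\epsilon_1$.
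\begin{enumerate}
\item (\textbf{Global existence on and above the threshold}). If $\alpha\ge\m_+(V)$, then the solution is smooth on $[0,\infty)\times\R^3$, and
\[
|\varrho-\bar\varrho|+|v|+|\nabla(\varrho,v)|\le C\frac{|\alpha|+\|V\|}{1+t+r}.
\]
\item (\textbf{Shock formation below the threshold}). If $\alpha<\m_+(V)$, then
\[
\exp\Big(\frac{9}{10\sigma(\m_+(V)-\alpha)}\Big)\le\Tm<\infty .
\]
On $[0,\Tm)\times\R^3$, we have $|\varrho-\bar\varrho|+|v|\le C(|\alpha|+\|V\|)$, while $\nabla(\varrho,v)$ is unbounded.
\item (\textbf{Regularity and positivity}). $|\m_+(V)-\m_+(V')|\le C\|V-V'\|$. Moreover, $\m_+(V)=0$ if and only if $V=0$.
\item (\textbf{Location of the threshold}). For $V\neq0$, and with $\m_0$ as in \eqref{E:M0},
\[
|\m_+(V)-\m_0(V)|\le C\|V\|^2\ln(1/\|V\|).
\]
\item (\textbf{The solutions on the threshold}). Let $P^\infty$ be defined with $\epsilon=\epsilon_0$. If $\alpha\ge\m_+(V)$, then
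\[
\tfrac9{10}\big(\alpha-\m_+(V)\big)\le\inf_{\xi,\omega}\ \jb\xi^2P^\infty[(\alpha,V)](\xi,\omega)\le\tfrac{11}{10}\big(\alpha-\m_+(V)\big).
\]
In particular, a global solution lies on the threshold exactly when this infimum vanishes.
\item (\textbf{Results to the past}). The same statements hold for $t\le0$, with $\m_-(f,v_0):=\m_+(f,-v_0)$ in place of $\m_+$. The solution is smooth on all of $\R^{1+3}$ if and only if $\alpha\ge\max\{\m_+(V),\m_-(V)\}$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{T:MAIN}}

We take $\epsilon=\epsilon_0$ unless we say otherwise, and we may assume that $\eta\le1/100$. Fix $C_2\ge1$ such that $\jb q^2|\Rad[(0,V)]|\le C_2\|V\|$. We set
\[
C_3:=2C_2+1,\qquad\alpha_0:=\epsilon_0/2,\qquad\epsilon_1:=\alpha_0/(3C_3).
\]

\step{Construction of $\m_+$ and proof of Point 3}
Let $(\alpha,V)$ and $(\alpha',V')$ lie in the ball of radius $\epsilon$. If $\alpha'-\alpha\ge C_3\|V'-V\|$, then \eqref{E:RAD} gives
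\[
\jb\xi^2\Rad[(\alpha'-\alpha,V'-V)]\ge\eta\big(\alpha'-\alpha+\|V'-V\|\big).
\]
Since $P^\infty\ge0$, Proposition~\ref{P:COMP} with $d=0$ shows that
\begin{equation}\label{E:MONO}
\left.\begin{array}{c}(\alpha,V)\text{ is future-global}\\ \alpha'-\alpha\ge C_3\|V'-V\|\end{array}\right\}\ \Longrightarrow\ (\alpha',V')\text{ is future-global}.
\end{equation}
The datum $(0,0)$ is future-global, and hence so is $(C_3\|V\|,V)$.

For fixed $V$, consider the set of $\alpha\in[-\alpha_0,\alpha_0]$ such that $(\alpha,V)$ is future-global. By \eqref{E:MONO} and Corollary~\ref{C:CRIT}, it is a closed interval, which we denote by $[\m_+(V),\alpha_0]$. We have $\m_+(V)\le C_3\|V\|$. Applying \eqref{E:MONO} to $(\m_+(V),V)$ gives $\m_+(V')\le\m_+(V)+C_3\|V'-V\|$, so $\m_+$ is Lipschitz. By Proposition~\ref{P:MASS}, $\m_+(V)\ge0$, with equality only if $V=0$.

\step{Proof of Points 1 and 2}
By construction, $\Tm=\infty$ exactly when $\alpha\ge\m_+(V)$. For the pointwise bounds, we take $\epsilon=\|\dat\|$. If $\Tm=\infty$, they follow from Proposition~\ref{P:TAME}, \eqref{E:SIGN} and \eqref{E:FRAME}. If $\Tm<\infty$, let $T$ be the first time at which $y=-\kappa/2$ somewhere in $\zone$. Proposition~\ref{P:TAME} gives $|\p\phi|\lesssim\epsilon$ up to time $T$, and Proposition~\ref{P:SHOCK} gives $|\p\phi|\le T^{-1/2}\le\epsilon$ afterwards. The gradient is unbounded by the continuation criterion.

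For the lower bound on $\Tm$, we return to $\epsilon=\epsilon_0$ and apply Proposition~\ref{P:COMP} with
\[
\dat=(\m_+(V),V),\qquad\dat'=(\alpha,V),\qquad d=(1+\eta)(\m_+(V)-\alpha).
\]

\step{Proof of Point 4}
Here we take $\epsilon=(C_3+1)\|V\|$, with the corresponding $\eta$. Let $\alpha:=\m_0(V)+\eta\epsilon$. Then $|\alpha|\le C_3\|V\|$, and Lemma~\ref{L:LIN} gives $\jb\xi^2\Rad[(\alpha,V)]\ge\eta\epsilon$. By Proposition~\ref{P:COMP} with $\dat=0$ and $d=0$, the datum $(\alpha,V)$ is future-global. Thus $\m_+(V)\le\m_0(V)+\eta\epsilon$.

Conversely, $\dat:=(\m_+(V),V)$ is future-global and $\|\dat\|\le\epsilon$. At the entrance of each ray, we have $P=U_{qq}$. So \eqref{E:SIGN}, \eqref{E:ZONE} and Lemma~\ref{L:ENTRANCE} give
\[
0\le\jb\xi^2P^\infty[\dat]\le\jb\xi^2\Rad[\dat]+C\epsilon^2\ln(1/\epsilon).
\]
Taking the infimum over $(\xi,\omega)$ yields $\m_+(V)\ge\m_0(V)-C\epsilon^2\ln(1/\epsilon)$.

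\step{Proof of Point 5}
Let $\iota$ denote the infimum in the statement. All data on the segment from $(\m_+(V),V)$ to $(\alpha,V)$ are future-global. Letting $t\to\infty$ in \eqref{E:LIP} and using \eqref{E:SIGN}, we obtain $\iota\ge(1-\eta)(\alpha-\m_+(V))$.

Suppose that $\iota>(1+\eta)(\alpha-\m_+(V))$. Then \eqref{E:CONE} holds with $d=0$ for $\dat=(\alpha,V)$ and $\dat'=(\alpha',V)$, where $\alpha'$ is slightly less than $\m_+(V)$. So $(\alpha',V)$ is future-global, which contradicts the definition of $\m_+$.

\step{Proof of Point 6}
The equations \eqref{E:EULER} are invariant under $(t,v)\mapsto(-t,-v)$. The substitution $(q,\omega)\mapsto(-q,-\omega)$ in \eqref{E:M0} shows that $\m_0(f,-v_0)=\m_0(f,v_0)$. Point 6 therefore follows from Points 1--5. \qed

\begin{thebibliography}{99}

\bibitem{ASY} L. Abbrescia, J. Speck, and D. Yu, \emph{Two global stability theorems for small-data $3D$ compressible Euler solutions: Unique maximal globally hyperbolic developments with gradient-blowup \& smooth global existence in the entire spacetime}, arXiv:2609.08158 (2026).

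\bibitem{Al99} S. Alinhac, \emph{Blowup of small data solutions for a class of quasilinear wave equations in two space dimensions. II}, Acta Math. \textbf{182} (1999), 1--23.

\bibitem{Al01} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. \textbf{145} (2001), 597--618.

\bibitem{As} F. Asakura, \emph{Existence of a global solution to a semi-linear wave equation with slowly decreasing initial data in three space dimensions}, Comm. Partial Differential Equations \textbf{11} (1986), 1459--1487.

\bibitem{CEHS} G. Chen, F. A. El-Katri, Y. Hu, and Y. Shen, \emph{Global solution and singularity formation for the supersonic expanding wave of compressible Euler equations with radial symmetry}, J. Lond. Math. Soc. (2) \textbf{111} (2025), e70208.

\bibitem{Ch} D. Christodoulou, \emph{The Formation of Shocks in 3-Dimensional Fluids}, European Mathematical Society, Z\"urich, 2007.

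\bibitem{CM} D. Christodoulou and S. Miao, \emph{Compressible Flow and Euler's Equations}, International Press, Somerville, MA, 2014.

\bibitem{Gr} M. Grassin, \emph{Global smooth solutions to Euler equations for a perfect gas}, Indiana Univ. Math. J. \textbf{47} (1998), 1397--1432.

\bibitem{Ho} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, Berlin, 1997.

\bibitem{Jo79} F. John, \emph{Blow-up of solutions of nonlinear wave equations in three space dimensions}, Manuscripta Math. \textbf{28} (1979), 235--268.

\bibitem{Jo85} F. John, \emph{Blow-up of radial solutions of $u_{tt}=c^2(u_t)\Delta u$ in three space dimensions}, Mat. Apl. Comput. \textbf{4} (1985), 3--18.

\bibitem{Kl} S. Klainerman, \emph{Uniform decay estimates and the Lorentz invariance of the classical wave equation}, Comm. Pure Appl. Math. \textbf{38} (1985), 321--332.

\bibitem{KWYY} S. Klainerman, Q. Wang, S. Yang, and P. Yu, \emph{Inevitable shock formation for 3-D compressible Euler flows}, arXiv:2608.09843 (2026).

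\bibitem{Li} H. Lindblad, \emph{Global solutions of quasilinear wave equations}, Amer. J. Math. \textbf{130} (2008), 115--157.

\bibitem{Ma} A. Majda, \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer, New York, 1984.

\bibitem{SV} S. Shkoller and V. Vicol, \emph{The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions}, Invent. Math. \textbf{237} (2024), 871--1252.

\bibitem{Si} T. C. Sideris, \emph{Formation of singularities in three-dimensional compressible fluids}, Comm. Math. Phys. \textbf{101} (1985), 475--485.

\bibitem{Wa} Q. Wang, \emph{On global dynamics of 3-D irrotational compressible fluids}, arXiv:2407.13649.

\bibitem{Wh} G. B. Whitham, \emph{Linear and Nonlinear Waves}, Wiley, New York, 1974.

\bibitem{Yu} D. Yu, \emph{Nontrivial global solutions to some quasilinear wave equations in three space dimensions}, Ann. PDE \textbf{11} (2025), Paper No. 25.

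\end{thebibliography}

\end{document}
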